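# Gossip without geography: a polynomial lower bound and an algorithm below √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can an arbitrary network compute an average with near-linear communication, in time close to its diameter? We prove that it cannot. On $n$-node graphs of diameter at most 10, no algorithm performs approximate averaging, broadcast or leader election with $n^{1.02}$ bits in $n^{0.006}$ rounds. This holds for unrestricted randomized algorithms whose nodes know their neighbors' IDs. In particular, gossip with small messages needs polynomially many rounds, whereas polylogarithmically many suffice with large messages. We also give a small-message gossip algorithm that takes $\tilde O((nD)^{2/5})$ rounds on graphs of diameter $D\le n^{1/4}$. This refutes the conjectured optimality of $\tilde O(D+\sqrt n)$.

## 1. Introduction

Dimakis, Sarwate and Wainwright [1] showed that location information reduces the cost of gossip averaging on random geometric graphs from $\Theta(n^2)$ to $O(n^{3/2}\sqrt{\log n})$ transmissions. Path averaging [2] later made the cost near-linear. The general question is whether a good enough protocol can be both fast and cheap on every network, without geography.

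**Model.** Each node knows $n$, its input, its own ID and its neighbors' IDs (the standard $\mathrm{KT}_1$ assumption). IDs have $O(\log n)$ bits. Rounds are synchronous and local computation is free. Messages are point-to-point, and each costs its length in bits, at least one.

In a *gossip* round, each node calls at most one neighbor, and every call is answered. In a *CONGEST* round, every edge may carry $O(\log n)$ bits each way. We write $D$ for the diameter, and $\tilde O$ hides polylogarithmic factors.

### Previous results

The following bounds were known for broadcast.

| Source | Rounds | Communication |
|---|---|---|
| Censor-Hillel, Haeupler, Kelner, Maymounkov [3] | $O(D+\operatorname{polylog}n)$ | gossip, large messages |
| King, Kutten, Thorup [4] | $\tilde O(n)$ | $\tilde O(n)$ bits |
| Ghaffari, Kuhn [5]; Gmyr, Pandurangan [6] | $\tilde O(D+n^{1-\kappa})$ | $\tilde O(n^{1+\kappa})$ bits |
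| Izumi, Kitamura, Masuzawa [7], one point of a trade-off | $\tilde O(n^{1/5}D+n^{2/5})$ | $\tilde O(n^{7/5})$ bits, CONGEST |
| Ghaffari, Kuhn [5] | $\tilde O(\sqrt{nD})$ | gossip, small messages |
| Dufoulon, Moses, Pandurangan [8] | $\tilde O(D+\sqrt n)$ | gossip, small messages |

Gmyr and Pandurangan ask whether fundamental problems in this model admit simultaneously optimal time and communication. Dufoulon, Moses and Pandurangan call the optimality of their bound a major open question and conjecture that it is optimal.

Superlinear communication bounds for broadcast were known under restrictions, such as comparison-based algorithms [9] or nodes that do not know their neighbors' IDs [10]. Robinson [11] proved an unrestricted bound for constructing sparse spanners, but it is near-linear at logarithmic stretch and does not apply to broadcast. To my knowledge, nothing excluded $\tilde O(n)$ bits together with $\tilde O(D)$ rounds.

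### New results

**Theorem 1.** For infinitely many $n$, no algorithm solves any of the following with probability $2/3$ on all $n$-node graphs of diameter at most 10, within $n^{0.006}$ rounds and $n^{1.02}$ bits in total. Shared randomness is allowed.

- (a) *Averaging:* given inputs $x\in\{0,\pm1\}^n$, output estimates $\hat x$ with $\|\hat x-x_{\rm ave}\mathbf 1\|_2\le\|x\|_2/5$.
- (b) *Broadcast* of one bit from one source.
- (c) *Leader election,* with IDs from $\{1,\dots,n^3\}$.

In particular, gossip with $n^{0.01}$-bit messages needs $\Omega(n^{0.006})$ rounds for these problems.

The error measure in (a) is that of [1].

**Theorem 2.** Suppose the nodes know an upper bound $D\le n^{1/4}$ on the diameter. There is a gossip algorithm with $O(\log n)$-bit messages and private coins that, with high probability, builds a rooted spanning tree of depth $\tilde O((nD)^{2/5})$ in $\tilde O((nD)^{2/5})$ rounds. Broadcast, leader election and exact averaging of $O(\log n)$-bit inputs follow within the same bound.

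Thus $\tilde O(D+\sqrt n)$ is not optimal for any $D\le n^{1/4-\varepsilon}$. At diameter 10, the complexity of small-message gossip lies between $n^{0.006}$ and $\tilde O(n^{0.4})$.

I do not determine the exact exponent, and the constant $0.006$ is not optimized. The hard graphs are not geometric. The lower bound concerns pairwise communication, not radio transmissions heard by all neighbors at once.

## 2. The hard networks

Let $L$ be a large multiple of 6, and put
$$\lambda=L^5,\qquad t=\lambda^{31},\qquad m=\lambda^{33},\qquad n=3Lm=3L^{166}.$$
Note that $n^{0.006}=o(L)$.

Arrange $L$ *clusters* in a ring. Cluster $j$ consists of three *classes* $Z_j,A_j,B_j$, each of $m$ *positions*. Fix the following objects on pairwise distinct positions:

- $2t$ pairs in $Z_j\times Z_{j+1}$ for each $j$ modulo $L$, called *links*;
- one pair in $Z_i\times Z_j$ for each $i<j$ with $j-i$ odd, called a *shortcut*;
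- a *source* in $Z_1$.

In the distribution $\mathcal R$, every link and every pair in $Z_j\times A_j$ or $A_j\times B_j$ is an edge independently with probability $1/2$. A uniformly random bijection $\mathrm{id}$ assigns the IDs $1,\dots,n$ to the positions. The distribution $\mathcal S$ is $\mathcal R$ with all shortcuts added.

Nodes see IDs, not positions. Inputs are fixed, and are constant on each class except possibly at the source. So a node may be told its own cluster, but is not told those of its neighbors.

With probability $1-o(1)$, any two nodes of $Z_j\cup B_j$ have a common neighbor, every node of $A_j$ has a neighbor in $Z_j$, and consecutive clusters are joined by an edge. Then $\mathcal R$ is connected with diameter at least $L/2$, while $\mathcal S$ has diameter at most $3+1+2+1+3=10$. Filtser, Kapralov and Nouri [12] proposed a related hidden-edge instance for graph sketching.

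**Theorem 3.** Consider any randomized protocol in which any node may send to any other node, adjacent or not. Suppose it runs for at most $2^{n^{0.001}}$ rounds and is aborted if it is about to exceed $n^{1.02}$ bits. If it is not aborted, each node outputs one bit. Then the joint laws of the map $\mathrm{id}$, the messages and the outputs under $\mathcal R$ and under $\mathcal S$ have total variation distance $O(1/L)$.

So even estimating the diameter within a factor $n^{0.006}$ needs more than $n^{1.02}$ bits. Taking node 1 as a referee, arbitrary $n^{0.01}$-bit sketches of the nodes' neighborhoods cannot yield a spanner of stretch $n^{0.006}$. A polynomial bound in that model was anticipated in [12], and was proved for a restricted class of linear sketches in [13].

**Proof of Theorem 1.** By Theorem 3, it suffices to find a necessary condition for success, stated in terms of output bits, that has probability at most $1/2+o(1)$ under $\mathcal R$. In $\mathcal R$, information crosses only $o(L)$ clusters in the allowed time.

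(a) Give input $\beta\in\{\pm1\}$ to a contiguous third of the ring, and 0 to the rest. Each node outputs whether its estimate is positive. If half the nodes of the opposite third have the wrong sign, the error is at least $\frac13\sqrt{n/6}>\frac15\sqrt{n/3}$. So success requires a strict majority of them to be right. Their outputs do not depend on $\beta$, so for one value of $\beta$ this has probability at most $1/2$.

(b) The output of a node opposite the source does not depend on the source's bit.

(c) Use no inputs and a random set of $n$ IDs from $\{1,\dots,n^3\}$. Theorem 3 applies to each such set after renaming. Fix the coins. Split the ring into halves, and trim $\lceil n^{0.006}\rceil+1$ clusters from both ends of each half.

The outputs on the two resulting arcs depend on disjoint sets of IDs and edges, and the IDs are within distance $1/n$ of being independent. So the two events that an arc contains a leader are independent up to $o(1)$. By rotational symmetry they have the same probability $q$, and there is a unique leader lying outside the arcs with probability $o(1)$. The success probability is therefore at most $2q(1-q)+o(1)\le 1/2+o(1)$.

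Finally, a gossip round can be simulated by two ordinary rounds and at most $2n$ messages. ∎

## 3. Proof of Theorem 3

Fix all coins, so that the protocol is deterministic. Let $\mathcal D$ be $\mathcal R$ with any subset of the shortcuts added. A position in some $Z_j$ is *free* if it is not the source or an endpoint of a link or an added shortcut. Fix free positions $z_j\in Z_j$, and let $\mathcal D^{ij}$ be $\mathcal D$ with the edge $z_iz_j$ added. Put $\delta=1/\lambda$, and let $\tau$ be the transcript, defined below.

**Proposition 4.** If $j-i$ is odd, the laws of $(\mathrm{id},\tau)$ under $\mathcal D$ and $\mathcal D^{ij}$ are within distance $O(L^2\delta)$.

Adding the shortcuts one at a time then gives distance $O(L^4\delta)=O(1/L)$, which proves Theorem 3.

**Idea.** We add an edge without changing any message. Each endpoint compensates by changing some edges to "helpers" in $A$. The helpers compensate by changing edges to "hubs" in $B$. If the two clusters are adjacent, the change at the hubs can be absorbed by toggling links, because there are far more links than the hubs have communicated bits.

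The change seen by the hubs depends on the endpoints' IDs $u,v$. We show that it can be defined for typical $u,v$ regardless of which clusters really contain them. We then assign the IDs $u,v,u,v,\dots$ virtually to clusters $i,\dots,j$, and cancel the intermediate changes in pairs.

The parity condition is necessary. A shortcut with $j-i$ even destroys bipartiteness, which short sketches detect [14].

### 3.1 Preliminaries

Logarithms are natural unless marked otherwise. We write $X\approx_\varepsilon X'$ if the two laws are within total variation distance $O(\varepsilon)$. We use Pinsker's inequality and two standard facts.

**(I1)** Let $F\subseteq\{0,1\}^d$ have density $\alpha>0$. For $x$ uniform in $F$, the *bias* of coordinate $q$ is $\beta_q=|\Pr(x_q=1)-\Pr(x_q=0)|$. Then $\sum_q\beta_q^2\le2\log(1/\alpha)$. This follows from subadditivity of entropy, since a bit of bias $\beta$ has entropy at most $\log2-\beta^2/2$.

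**(I2)** Let $M$ and $\alpha>0$ be random variables with $\mathbb E[\mathbf 1_{M=\mu}/\alpha]\le c$ for every value $\mu$. Then $\mathbb E\log(1/\alpha)\le H(M)+\log c$. Indeed, if $f$ is the mass function of $M$, then $\mathbb E[f(M)/\alpha]\le c$, and Jensen's inequality applies.

**Transcripts.** Let $Q=\lfloor n^{1.02}\rfloor$, and let $T^*$ be the last round through which at most $Q$ bits are sent. The *record* $M_w$ of position $w$ consists of:

- the number $T^*$;
- all messages sent or received by $w$ through round $T^*$, each with its round and the other party's ID;
- a last entry, which is $w$'s output if the protocol finished, and otherwise the number of bits $w$ would send in the next round, capped at $Q+1$.

The transcript is $\tau=(M_w)_w$. A record *fits* a graph at $w$ if the program of $w$, given its neighbor IDs in that graph and the recorded incoming messages, produces the recorded outgoing messages and last entry.

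For a fixed map $\mathrm{id}$, induction on rounds gives two facts about transcripts that occur on some graph.

**(F1)** The transcript of $G$ is $\tau$ if and only if $\tau$ fits $G$ at every position.

**(F2)** If two transcripts agree on a nonempty set of positions, and both fit the same graph at all other positions, then they are equal.

**Symmetry.** Permuting positions within classes, carrying IDs and edges along and fixing the source, does not change the execution. If the permutation also fixes the added shortcuts and maps links to links, it preserves the distribution. All appeals to symmetry below are of this kind.

Let $w$ be free, or lie in some $A_j$ or $B_j$. It is symmetric to at least $m/2$ positions, so it sends and receives $O(Q/m)$ bits in expectation. Encoding rounds and IDs costs a further factor $O(n^{0.001})$. Hence
$$H(M_w)=O(Ln^{0.021})\le\lambda. \tag{1}$$

For $1\le j<L$, let $\mathcal M^j$ be the equal mixture of $\mathcal D$ and $\mathcal D^{j,j+1}$. This is the same model with $z_jz_{j+1}$ as one more link. So (1) also holds under $\mathcal M^j$, with $z_j,z_{j+1}$ no longer counted as free.

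### 3.2 Local repairs

Put
$$r=\lambda^3,\qquad k=\lambda^9,\qquad R=\lambda^{13},\qquad P=\lambda^{16}.$$
Fix an ordered list of $k$ *hubs* in each $B_j$. Let $\sigma$ be the list of all hub records, so that $H(\sigma)\le Lk\lambda\le\lambda^{11}$.

A *port* in cluster $j$ is a position $z\in Z_j$ together with an ordered list of $r$ *helpers* in $A_j$. Its *state* consists of two items for each helper $a$: the edge bit $x_a$ of $za$, and the row $b_a\in\{0,1\}^k$ of edge bits from $a$ to the hubs of its cluster. Given a *partner* position $z'$, let $\epsilon$ be the edge bit of $zz'$. Holding all other edges fixed, define
$$F_z=\{(\epsilon,x):M_z\text{ fits}\}\subseteq\{0,1\}^{1+r},\qquad F_a=\{(x_a,b_a):M_a\text{ fits}\}\subseteq\{0,1\}^{1+k}.$$

For every subset $F$ of either cube, choose a uniformly random maximum matching between its points with first bit 0 and its points with first bit 1. Call this family of matchings $\Theta$. It is independent of the network.

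A port is *movable* if the actual point of $F_z$, and that of every $F_a$, is matched. To *move* it, replace $(\epsilon,x)$ by its mate $(1-\epsilon,x')$. Then, for each $a$ with $x'_a\ne x_a$, replace $(x_a,b_a)$ by its mate.

After a move, the records of $z$ and its helpers still fit. The port remains movable, and a second move undoes the first.

We call the port we fix at $z_j$ the *main port* of cluster $j$.

**Lemma 5.** Under $\mathcal D$, for $i\ne j$, the main port at $z_i$ with partner $z_j$ is movable with probability $1-O(\delta)$.

*Proof.* Let $w$ be $z_i$, with $d=r$, or one of its helpers, with $d=k$. The coordinates of $F_w$ correspond to a *block* of $d+1$ positions. Its *leading* position is $z_j$ in the first case and $z_i$ in the second. Call it block 1. Choose $d-1$ further disjoint blocks from the same classes, with free leading positions.

Let $\mathcal B$ consist of $\mathrm{id}(w)$, the set of $w$'s neighbor IDs, and the unordered set of IDs in each block. Let $J_q$ be the leading ID of block $q$. Given $\mathcal B$, the $J_q$ are independent, and each is uniform on the *eligible* IDs of its block. If $w$ is a helper, all IDs of the block are eligible. If $w=z_i$, the eligible IDs are the non-neighbors. By independence, symmetry and (1),
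$$I(M_w;J_1\mid\mathcal B)\le\lambda/d. \tag{2}$$

With its coordinates indexed by IDs, $F_w$ is determined by $(\mathcal B,M_w)$. Let $\alpha$ be its density. Given all IDs and the other edges of $w$, the $d+1$ actual bits take any particular value with probability at most $2^{-d}$. They always lie in $F_w$. So (I2) applies with $c=2$, and $\mathbb E\log(1/\alpha)\le\lambda+\log2$.

The number $N$ of eligible IDs in block 1 is either $d+1$ or $1+\mathrm{Bin}(d,1/2)$, so $\mathbb E[1/N]\le2/d$. By (I1) and Cauchy–Schwarz, a fresh uniform eligible coordinate has expected bias at most
$$\mathbb E\sqrt{2\log(1/\alpha)/N}=O(\sqrt{\lambda/d}).$$
By (2) and Pinsker's inequality, the same bound holds for the coordinate $J_1$.

Over the choice of $\Theta$, any point of $F_w$ is unmatched with probability at most twice the bias of $J_1$. A union bound gives failure probability $O(\sqrt{\lambda/r}+r\sqrt{\lambda/k})=O(\delta)$. ∎

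### 3.3 The context

In addition to the main ports, fix the following ports, so that all ports are pairwise disjoint.

- Between each two consecutive clusters, choose $R$ links and put a port at both ends of each, the two ends being partners. Such a link with its two ports is a *switch*.
- In each cluster, put $P$ further ports at free positions. These are the *probes*.

Write $y=(y_1,\dots,y_L)$ for the states of the main ports.

A switch's *configuration* consists of its link bit and its two states. To *toggle* a switch, move both ports if both are movable, which flips their common link bit. Otherwise do nothing. The switch's *orbit* is the unordered set consisting of its configuration and the toggled configuration. Since ports are disjoint, a move does not change the sets $F$ of any port. So toggles are commuting involutions, and they preserve fitting at every position except possibly the hubs.

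The *data* of a port at $z$ is $X=(U,E)$, where $U=\mathrm{id}(z)$. The entry $E$ lists $M_z$ and, for each helper $a$, the mate of $(x_a,b_a)$, or $\bot$ if there is none. The data does not refer to a partner. Write $X_j=(U_j,E_j)$ for the data of main port $j$. By (1), the state and data of a port at a free position have entropy $O(rk)=O(\lambda^{12})$.

Define three random variables.

- $W$ consists of $\Theta$, the IDs of all $A$- and $B$-positions, and all $Z$–$A$ and $A$–$B$ edge bits, indexed by positions.
- $Y_p$ consists of $\sigma$, the orbits of all switches, and the data of the first $p$ probes in each cluster.
- $C_p$ is $(W,Y_p)$ with the states of the main ports and the switch ports deleted from $W$.

The variable $W$ determines the set of IDs used on $\bigcup_jZ_j$, but says nothing about their assignment to positions.

The next lemma uses the pinning technique of Montanari and of Raghavendra and Tan [15].

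**Lemma 6.** Let $V_j=(y_i,X_i)_{i\ne j}$. There is $p<P$ such that, under $\mathcal D$,
$$I(X_j;V_j\mid C_p,y_j)=O(\delta^2)\quad\text{for all }j.$$

*Proof.* Exchange main port $j$ with probe $p+1$ of the same cluster. This relabels $(C_p,y_j)$ bijectively and fixes $V_j$. So we may replace $X_j$ by that probe's data without changing the displayed quantity, which is therefore at most $I(Y_{p+1};V_j\mid C_p,y_j)$.

By the chain rule, these bounds sum over $p<P$ to at most $H(V_j)=O(L\lambda^{12})$. Summing over $j$ and averaging over $p$ gives $O(L^2\lambda^{12}/P)=O(\delta^2)$. ∎

Fix this $p$, and write $Y=Y_p$ and $C=C_p$. We use the same definitions under $\mathcal D^{ij}$ and $\mathcal M^j$. Under both $\mathcal D$ and $\mathcal M^j$,
$$H(Y)=O(\lambda^{11}+LR\lambda^{12}+LP\lambda^{12})=O(\lambda^{29}). \tag{3}$$

### 3.4 Reduction to a counting function

Let $\Psi(y)$ be the number of ways to choose one configuration from each switch orbit so that all hub records fit when the main states are $y$. Hubs have neighbors only in the classes $A_j$. Hence **the function $\Psi$ is determined by $C$.**

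On $[0,\infty)$, put $\rho(a,b)=|a-b|/\max(a,b)$, with $\rho(0,0)=0$. For positive arguments this equals $1-e^{-|\log a-\log b|}$. It is a metric bounded by 1.

Under $\mathcal D$, let $y^{ij}$ be the state vector obtained by moving main ports $i$ and $j$ as partners. A port that is not movable keeps its state. Define
$$\eta_{ij}=\mathbb E_{\mathcal D}\,\rho\big(\Psi(y),\Psi(y^{ij})\big).$$

**Lemma 7.** The law of $(\mathrm{id},\tau,C,y^{ij})$ under $\mathcal D$ is within distance $\eta_{ij}+O(\delta)$ of the law of $(\mathrm{id},\tau,C,y)$ under $\mathcal D^{ij}$.

*Proof.* Let $\mathcal I$ consist of $\mathrm{id},\tau,C$ and the bits of the links that are not switches. In both distributions, every sample point $(\Theta,\mathrm{id},G)$ has the same probability $\kappa$.

Take a value $(\mathcal I,y)$ that occurs under $\mathcal D$. By (F1), the sample points that produce it are exactly the choices counted by $\Psi(y)$. So its probability is $\kappa\Psi(y)$.

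This value determines whether both main ports are movable. Suppose they are. Moving them adds the edge $z_iz_j$ and preserves fitting away from the hubs. By (F1), each choice counted by $\Psi(y^{ij})$ is then a sample point of $\mathcal D^{ij}$ with the same transcript. It also has the same orbits and probe data. So $(\mathcal I,y^{ij})$ has probability at least $\kappa\Psi(y^{ij})$ under $\mathcal D^{ij}$.

For fixed $\mathcal I$, the move is injective on movable states. The two laws therefore have common mass at least
$$\mathbb E_{\mathcal D}\Big[\mathbf 1_{\text{both movable}}\min\big(1,\Psi(y^{ij})/\Psi(y)\big)\Big].$$
By Lemma 5, this is at least $1-\eta_{ij}-O(\delta)$. ∎

It remains to show that $\eta_{ij}=O(L^2\delta)$ when $j-i$ is odd. We start with adjacent clusters.

**Lemma 8.** For $1\le j<L$, we have $\eta_{j,j+1}=O(\delta)$.

*Proof.* Work under $\mathcal M^j$, and regard main ports $j$ and $j+1$ as one more switch. For a 0/1 vector $\omega$ indexed by all switches, let $G^\omega$ be $G$ with the indicated switches toggled. Let $\Omega$ be the set of $\omega$ for which the hub records of $G$ fit $G^\omega$. Its density $\alpha$ is positive, since $0\in\Omega$.

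Fix $\Theta$, $\mathrm{id}$ and a value $\sigma_0$. Let $\mathcal G$ be the set of graphs in the support that have hub records $\sigma_0$. For $G\in\mathcal G$, let $[G]$ be the set of all $G^\omega$.

If $[G]$ and $[G']$ intersect, then $G$ and $G'$ have the same transcript by (F2). They then have the same toggles, so $[G]=[G']$. By (F1), exactly an $\alpha$ fraction of $[G]$ lies in $\mathcal G$. Hence
$$\sum_{G\in\mathcal G}\frac1{\alpha(G)}=\Big|\bigcup_{G\in\mathcal G}[G]\Big|.$$
The right side is at most the size of the support, on which $G$ is uniform. So $\mathbb E[\mathbf 1_{\sigma=\sigma_0}/\alpha]\le1$, and (I2) gives $\mathbb E\log(1/\alpha)\le\lambda^{11}$.

The $R+1$ switches between clusters $j$ and $j+1$ are symmetric. By (I1), the bias $\beta$ of the extra switch in $\Omega$ satisfies $\mathbb E\beta^2\le2\lambda^{11}/R=2\delta^2$. Conditioning on its link being absent gives $\mathcal D$ and costs a factor of at most 2. When both of its ports are movable,
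$$\beta=\frac{|\Psi(y)-\Psi(y^{j,j+1})|}{\Psi(y)+\Psi(y^{j,j+1})}\ge\frac12\,\rho\big(\Psi(y),\Psi(y^{j,j+1})\big).$$
Lemma 5 bounds the probability of the remaining case. ∎

### 3.5 Moves with arbitrary IDs

Let $\pi$ be the uniform distribution on the IDs of $\bigcup_jZ_j$. It is determined by $C$, and also by $W$. Write $\mathrm{KL}(\xi\mid V\,\|\,\mu)$ for the expected relative entropy of the conditional law of $\xi$ given $V$ with respect to $\mu$.

**Lemma 9.**

(a) Under $\mathcal D$, for $i\ne j$, we have $\mathrm{KL}(U_i,U_j\mid C,y\,\|\,\pi^2)=O(\delta^2)$.

(b) The laws of $(C,U_j,U_{j+1},y)$ under $\mathcal D$ and $\mathcal D^{j,j+1}$ are within distance $O(\delta)$.

*Proof.* (a) Take the pair $(z_i,z_j)$ and $t-1$ further disjoint pairs of free positions in $Z_i\times Z_j$, avoiding all ports. Let $\xi_1,\dots,\xi_t$ be their pairs of IDs.

Given $W$, these $2t$ IDs are a uniform sample without replacement. Its relative entropy with respect to sampling with replacement is $O(t^2/m)=O(\lambda^{29})$. By superadditivity of relative entropy with respect to a product measure, and by (3),
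$$\sum_q\mathrm{KL}(\xi_q\mid W,Y\,\|\,\pi^2)\le\mathrm{KL}(\xi_1,\dots,\xi_t\mid W\,\|\,\pi^{2t})+H(Y)=O(\lambda^{29}).$$
Exchanging two pairs of positions relabels $W$ and fixes $Y$. So the $t$ terms are equal, and each is $O(\delta^2)$. Finally, $(C,y)$ is a function of $(W,Y)$.

(b) Repeat the argument under $\mathcal M^j$, using the link $z_jz_{j+1}$ and $t-1$ other links between the same clusters that are not switches. Include each link's bit in $\xi_q$, and use $\pi^2$ times a fair bit as the reference measure. It follows that the bit of $z_jz_{j+1}$ has mutual information $O(\delta^2)$ with $(W,Y,U_j,U_{j+1})$. Pinsker's inequality gives the claim. ∎

Under $\mathcal D$, the neighbors of $z_j$ all lie in $A_j$. So $F_{z_j}$ is determined by $C$, $U_j$, $M_{z_j}$ and the partner's ID $v$. The state of main port $j$ after its move is therefore a function
$$\mathrm{Move}_j(C,y_j,U_j,E_j,v),$$
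and this function does not depend on the partner's cluster.

For any IDs $u,v$ and any value of $C$, define a Markov kernel $\Gamma_j^{u,v}$ on the states of port $j$ as follows. From $y_j$, draw $E$ from the conditional law of $E_j$ under $\mathcal D$, given $C$, $y_j$ and $U_j=u$. Then go to $\mathrm{Move}_j(C,y_j,u,E,v)$. In undefined cases, stay at $y_j$.

Now draw $(C,y)$ from $\mathcal D$, draw $u,v$ independently from $\pi$, and put $\Xi=(C,u,v)$. Set
$$\Gamma_j=\Gamma_j^{u,v}\ \text{ for odd }j,\qquad \Gamma_j=\Gamma_j^{v,u}\ \text{ for even }j.$$
Given $\Xi$, the kernel $\Gamma_j$ reads and changes only coordinate $j$ of $y$. Different kernels use independent randomness.

**Lemma 10.** For odd $i$ and even $j$, with the left side drawn under $\mathcal D$,
$$(C,U_i,U_j,y,y^{ij})\approx_\delta(\Xi,y,\Gamma_i\Gamma_jy).$$

*Proof.* Compare the true law of $(C,y,U_i,U_j,E_i,E_j)$ with the law used to generate the right side. By the chain rule, the relative entropy is
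$$\mathrm{KL}(U_i,U_j\mid C,y\,\|\,\pi^2)+I(E_i;y,U_j\mid C,y_i,U_i)+I(E_j;y,U_i,E_i\mid C,y_j,U_j).$$
The first term is $O(\delta^2)$ by Lemma 9(a). The other two are at most $I(X_i;V_i\mid C,y_i)$ and $I(X_j;V_j\mid C,y_j)$, which are $O(\delta^2)$ by Lemma 6. Apply Pinsker's inequality, and then apply the functions $\mathrm{Move}$ to both laws. ∎

### 3.6 Cancellation along the ring

For $1\le h<L$, the kernel $\Gamma_h\Gamma_{h+1}$ has two properties:
$$\mathbb E\,\rho\big(\Psi(y),\Psi(\Gamma_h\Gamma_{h+1}y)\big)=O(\delta), \tag{4}$$
$$(\Xi,\Gamma_h\Gamma_{h+1}y)\approx_\delta(\Xi,y). \tag{5}$$
Property (4) follows from Lemmas 8 and 10. For (5), let $\mathbf U$ list $U_h$ and $U_{h+1}$ with the odd index first. Then
$$(\Xi,\Gamma_h\Gamma_{h+1}y)\approx_\delta(C,\mathbf U,y^{h,h+1})_{\mathcal D}\approx_\delta(C,\mathbf U,y)_{\mathcal D^{h,h+1}}\approx_\delta(C,\mathbf U,y)_{\mathcal D}\approx_\delta(\Xi,y).$$
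The four steps use, in order, Lemma 10, Lemmas 7 and 8, Lemma 9(b), and Lemma 9(a).

Apply at most $L$ such kernels in succession, starting from $y$. Kernels do not increase total variation distance. So by (5), every intermediate state $\tilde y$ satisfies $(\Xi,\tilde y)\approx_{L\delta}(\Xi,y)$. Since $\rho\le1$, property (4) shows that each step changes $\Psi$ by $O(L\delta)$ in expected $\rho$-distance. The whole sequence changes it by $O(L^2\delta)$.

Let $i<j$ with $j-i$ odd. Given $(\Xi,y)$, draw $\hat y_h$ by applying $\Gamma_h$ to $y_h$, independently for each $h$. Define two vectors:

- $y'$ is $y$ with coordinates $i+1,\dots,j-1$ replaced by those of $\hat y$;
- $y''$ is $y$ with coordinates $i,\dots,j$ replaced by those of $\hat y$.

Both intervals have even length, so each splits into disjoint adjacent pairs. The previous paragraph therefore applies to both vectors. Using the triangle inequality through $\Psi(y)$,
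$$\mathbb E\,\rho\big(\Psi(y'),\Psi(y'')\big)=O(L^2\delta),\qquad(\Xi,y')\approx_{L\delta}(\Xi,y).$$
Given $(\Xi,y')$, the vector $y''$ is distributed exactly as $\Gamma_i\Gamma_jy'$. Replacing $y'$ by $y$ costs $O(L\delta)$, so
$$\mathbb E\,\rho\big(\Psi(y),\Psi(\Gamma_i\Gamma_jy)\big)=O(L^2\delta).$$
By Lemma 10, $\eta_{ij}=O(L^2\delta)$. Lemma 7 now gives Proposition 4, and hence Theorem 3. ∎

## 4. Proof of Theorem 2

Notation in this section is independent of Section 3. Let $\ell$ be the largest power of two not exceeding $(nD)^{1/5}$, and put $T=\ell^2$. Then $T^2\le n$. We take $n$ large, and all probabilistic conclusions hold with high probability.

We follow Izumi, Kitamura and Masuzawa [7] in sampling edges, forming low-diameter parts, and recovering missed edges with sketches. Their boundary nodes use all their incident edges, which is too slow for gossip. We instead give each edge its own random boundary, which spreads this work over the part.

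### Tools

Suppose each edge of a subgraph is *owned* by one endpoint, and no node owns more than $q$ edges. Then a CONGEST round on that subgraph takes $O(q)$ gossip rounds. We also use four known results.

- **(T1)** In polylogarithmically many CONGEST rounds on a graph, the nodes can select a subgraph that preserves distances up to a factor $O(\log n)$, with each node owning polylogarithmically many edges. This is the Baswana–Sen spanner [16] with sampling probability $1/2$. Spanners of low ownership are used for gossip in [8].
- **(T2)** In $\tilde O(\ell)$ CONGEST rounds, a graph can be partitioned into parts with rooted spanning trees of depth $O(\ell\log n)$, so that each ball of radius $3\ell$ lies in one part with probability at least $1/2$ [17].
- **(T3)** A rooted tree of depth $h$ can find an edge of the network $G$ leaving its vertex set, if one exists, in $\tilde O(h+1)$ CONGEST rounds on the tree [4].
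- **(T4)** There is an $\mathbb F_2$-linear map from sets of ID pairs to $O(T\log n)$ bits that is injective on sets of size at most $T$, namely the syndrome map of a BCH code.

### Step 1: sample a backbone

Each node $u$ selects the edges to:

1. an arbitrary set $S_u$ of $\min(\deg u,T)$ neighbors;
2. $10T$ independent uniformly random neighbors;
3. each neighbor independently with probability $\min(1,T/\deg u)$.

Let $J$ be the resulting graph, and let $J_0$ consist of the first two kinds of edges. Each node owns $O(T)$ edges. Apply (T1) to $J$ to obtain a subgraph $H$, in $\tilde O(T)$ gossip rounds.

**Lemma 11.** There is $g=O(\log^2n)$, depending only on $n$, with the following properties.

(a) For each $d\le T^2$, the nodes of degree at least $d$ can be divided into at most $2n/d$ sets, called *$d$-cells*, within which all $H$-distances are at most $g$.

(b) Call an edge of $G$ *long* if its endpoints have $H$-distance more than $g$. Only $\tilde O(n/T)$ long edges have an endpoint of degree at most $T^2$.

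Part (b) is a distance analogue of the sampling theorem of Holm, King, Thorup, Zamir and Zwick [18].

*Proof.* (a) We first show that the ball of radius 3 about $v$ in $J_0$ has at least $\min(\deg(v)/2,T^2)$ nodes. Start with $U=\{v\}$. Expose the $10T$ random neighbors $u$ of $v$ one at a time, adding $S_u$ to $U$ each time. All of $U$ stays within distance 2 of $v$.

If at some point half the neighbors $u$ of $v$ have $S_u\cap U\ne\emptyset$, then they all lie in the ball. Until that happens, each sample has $S_u\cap U=\emptyset$ with probability at least $1/2$. In that case $v\notin S_u$, so $|S_u|=T$ and $U$ grows by $T$. A Chernoff bound proves the claim.

Now take a maximal set of nodes of degree at least $d$ with pairwise $J_0$-distance more than 6. Their balls are disjoint, so there are at most $2n/d$ of them. Assigning each node of degree at least $d$ to a nearest one gives cells with $J_0$-distances at most 12.

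(b) Fix a power of two $d\le T^2$, and consider the edges whose smaller endpoint degree lies in $[d,2d)$. If $d<T$, they all belong to $J$. Otherwise, given $J_0$, each is selected by rule 3 independently with probability at least $T/(2d)$.

Scan these edges in a fixed order, maintaining an initially empty graph on the $d$-cells. Call an edge *far* if its two cells are currently at distance more than $2\log_2n$. Insert it if it is far and selected.

The resulting graph has girth more than $2\log_2n$, and hence has $O(n/d)$ edges by the Moore bound. Each far edge is inserted with conditional probability at least $T/(2d)$. So there are $O((n/d+\log n)\,d/T)=\tilde O(n/T)$ far edges.

The endpoints of every other edge have $J$-distance $O(\log n)$, and so $H$-distance at most $g$. Summing over $d$ finishes the proof. ∎

### Step 2: recover missed edges

Repeat the following $O(\log n)$ times. Partition $H$ by (T2). In each part $P$, compute the depths
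$$\phi(v)=\min\big(3\ell,\operatorname{dist}_H(v,V\setminus P)\big).$$
An integer level $\theta\in(\ell,2\ell]$ is *blocked* if some $v\in P$ of degree at least $T\ell$ has $|\phi(v)-\theta|\le g$. If more than half the levels are blocked, the part stops. Otherwise it proceeds as follows.

1. The root announces $\ell/2$ unblocked levels, and a $\Theta(\log n)$-wise independent hash function $\theta(e)$ from edges to those levels.
2. Each $v\in P$ calls along every incident edge $e$ with $|\phi(v)-\theta(e)|\le g$. Both endpoints regard such an edge as *marked* for $P$.
3. Let $X_v$ be the set of unmarked edges $e$ at $v$ with $\theta(e)\le\phi(v)$. Let $X_P$ be the symmetric difference of the $X_v$ over $v\in P$. The part computes the syndrome of $X_P$ by summing along its tree.
4. If this syndrome decodes to at most $T$ pairs, the root announces them. Each announced pair that is an edge at a node of $P$ is kept by that node.

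Nodes of degree at least $T\ell$ make no calls in item 2. Every other node makes $O(Tg)$ calls, by the Chernoff bound for limited independence [19]. With pipelining, each repetition takes $\tilde O(T)$ rounds.

Finally, apply (T1) to $H$ together with all kept edges, and call the result $H'$. This also takes $\tilde O(T)$ rounds.

**Lemma 12.** There is a set of $\tilde O(n/T^2)$ *landmarks* such that every node is within $H'$-distance $\tilde O(D\ell)$ of a landmark.

*Proof.* We first record two properties of $X_P$.

*Every edge of $X_P$ is long.* Let $e=uv\in X_u$ with $u\in P$. Since $e$ is unmarked, $\phi(u)>\theta(e)+g$. If $e$ is not long, then $v\in P$ and $\phi(v)>\theta(e)$. So $e\in X_v$, and $e$ cancels.

*Every edge from a node of depth $3\ell$ to the outside of $P$ lies in $X_P$.* Such an edge is unmarked for $P$, since $g<\ell$, and it is contributed exactly once.

Call a part *bad* if one of the following holds:

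- (i) it contains a node of degree at least $T^2$;
- (ii) it contains no such node, but touches more than $T$ long edges;
- (iii) more than half its levels are blocked.

By Lemma 11(b), there are $\tilde O(n/T^2)$ parts of type (ii).

For type (iii), a node that blocks a level has depth more than $\ell-g>g$. So its entire $(T\ell)$-cell lies in the same part. Each such cell therefore blocks $O(g)$ levels, in at most one part per repetition. Hence the number of parts of type (iii) is $\tilde O(n/(T\ell^2))=\tilde O(n/T^2)$.

As landmarks, take the roots of all parts of types (ii) and (iii), one node from each $T^2$-cell, and one arbitrary node $o$. Every node of a bad part is within $H'$-distance $\tilde O(\ell)$ of a landmark.

By (T2), every node $u$ has depth $3\ell$ in some repetition. If its part in that repetition is not bad, then $X_P$ is recovered. Each $G$-neighbor of $u$ is then in the same part or joined to $u$ by a kept edge. So either $u$ is within $H'$-distance $\tilde O(\ell)$ of a landmark, or all its $G$-neighbors are within $H'$-distance $\tilde O(\ell)$ of $u$.

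From any node, follow a shortest path in $G$ toward $o$ until the first alternative holds. This takes at most $D$ steps. ∎

### Step 3: connect the components

If every node of a graph is within distance $h$ of one of $K$ landmarks, then every shortest path has at most $K(2h+1)$ nodes. So in every supergraph of $H'$, every component has diameter
$$\tilde O\big(D\ell\,n/T^2\big)=\tilde O\big(nD/T^{3/2}\big)=\tilde O(T).$$

Starting from $H'$, run $O(\log n)$ phases of Borůvka's algorithm. In each phase, every component finds its smallest ID by flooding and builds a breadth-first tree from that node. It then finds an outgoing edge by (T3) and adds it.

Each phase at least halves the number of components until one remains. Each node acquires at most one owned edge per phase, so a phase takes $\tilde O(T)$ gossip rounds. The final breadth-first tree spans $G$ and has depth $\tilde O(T)$. Since $T\le(nD)^{2/5}$, this proves Theorem 2. ∎
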